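\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\def\FF{{\mathbb F}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\GG{{\mathbb G}}
\def\CF{{\mathcal F}}
\def\CQ{{\mathcal Q}}
\def\CT{{\mathcal T}}
\def\OO{{\mathcal O}}

\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Trd}{\operatorname{Trd}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Arithmetic Ramanujan graphs are not locally-globally random}
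\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Fix a degree $d \geq 3$.  We show that the Ramanujan graphs of
Lubotzky-Phillips-Sarnak, of Morgenstern and of Pizer (the supersingular
isogeny graphs) stay at positive distance from random $d$-regular graphs in
the local-global topology.  The same holds for the Cayley graphs of all large
linear groups of bounded dimension over finite commutative rings, with
arbitrary generators.

For $d \geq 1000$ the difference is already visible in a graph colouring
problem.  For each of the three Ramanujan families there is a finite graph
$T$ such that every large member of the family has a homomorphism to $T$,
while a random $d$-regular graph is far from having one.

The proofs rest on colourings of arithmetic origin which show very few
patterns on large balls.  For an isogeny graph, a curve is coloured by the
approximate size of its smallest non-integer endomorphism.

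\section{Introduction}

The explicit Ramanujan graphs of Lubotzky, Phillips and Sarnak~\cite{LPS},
Morgenstern~\cite{Mo} and Pizer~\cite{Pi} are the standard substitutes for
random regular graphs.  It is natural to ask how far the substitution can be
trusted.

The usual comparison is spectral, and here the two kinds of graph agree.
They have the same limiting distribution of eigenvalues and, by Friedman's
theorem~\cite{Fr}, the same limiting spectral gap.  Pizer's graphs are used
in cryptography~\cite{CGL}, and several of their other statistics have been
compared experimentally with those of random graphs~\cite{adv}.  There are,
of course, differences in such matters as girth and symmetry, but these
disappear when a vanishing proportion of the edges is changed.

A much finer comparison, still insensitive to such changes, was introduced by
Bollob\'as and Riordan~\cite{BR} and by Hatami, Lov\'asz and
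Szegedy~\cite{HLS}.  Two graphs are close in their {\em local-global}
topology if each colouring of either one, with a bounded number of colours,
can be imitated on the other with nearly the same local statistics.  The
independence ratio, the maximum cut and the minimum bisection are all
continuous in this topology.  If the non-bipartite arithmetic Ramanujan
graphs had the same local-global limit as random regular graphs, they would
therefore imitate random graphs in all problems of this kind at once.  The
problem we consider is whether they do.  We know of no place where it is
recorded as a formal conjecture, but it is a precise form of the expectation
that these graphs behave randomly.

The closest earlier work is that of Kamber and Kaufman~\cite{KK}.  They show
that certain arithmetic Ramanujan graphs, including some of Morgenstern's,
contain small sets that expand much worse than those of a random graph.
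Their sets are orbits of a group defined over a proper closed subfield of the
local field that defines the graph.  The graphs of Lubotzky-Phillips-Sarnak
and of Pizer come from $\QQ_p$, which has no such subfield, and as far as we
know the problem was open for them.

We show that the answer is negative for all three families, in every degree.
Theorem~\ref{thm:lg} and Corollary~\ref{cor:lg} say that every large graph in
one of these families has a colouring, with a bounded number of colours,
whose edge statistics cannot be approximated on a random regular graph.  This
applies equally to all Cayley graphs of large linear groups of bounded
dimension, so it does not help to choose the generators of $\SL_2(\FF_q)$ at
random.  In large degree we prove more.  Theorem~\ref{thm:hom} gives a finite
graph $T$ such that all large graphs of the family are $T$-colourable, while
a random regular graph is not, even after a fixed proportion of its edges is
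deleted.  We do not decide whether the independence ratio or the ordinary
chromatic number of these graphs differs from the random value.

On the random side we use only the edge-vertex entropy inequality.  This is a
known first moment bound, found in the work of Backhausz and
Szegedy~\cite{BS} and, in the language of the $f$-invariant, of
Bowen~\cite{Bow}; it is recalled in section~\ref{sec:basic}.  In
section~\ref{sec:refine} we observe that it forces the entropy of a
sufficiently fine colouring to grow exponentially under colour refinement.
Sections~\ref{sec:cayley} and~\ref{sec:isogeny} construct fine colourings of
arithmetic graphs whose entropy grows only polynomially.  In both cases the
colours on a whole ball are determined by the position of one point in a
hyperplane arrangement of small dimension.  For Cayley graphs the point lies
on a torus; the idea of viewing a congruence graph as a discretized torus
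goes back to Margulis~\cite{Ma} and Gabber-Galil~\cite{GG}.  For isogeny
graphs it is the shape of the Gross lattice~\cite{Gr}, and the colour records
the size of the smallest non-integer endomorphism, a quantity studied by
Elkies~\cite{El} and by Love and Boneh~\cite{LB}.  The main theorems are
deduced in section~\ref{sec:compare}.

Throughout, $d \geq 3$ is fixed, logarithms are natural, and $H$ denotes
Shannon entropy.  We write $h(t) = -t \log t - (1-t)\log(1-t)$.  The symbol
$\GG_N$ denotes a uniformly random simple $d$-regular graph on $N$ vertices,
where $dN$ is even.  An event holds {\em with high probability} if its
probability tends to one exponentially fast in $N$.

\section{Basic definitions and properties} \label{sec:basic}

By a {\em $d$-regular graph} $X$ we mean a finite set $V$ together with a
symmetric matrix $A = (A_{vu})_{v,u \in V}$ of non-negative integers whose
rows sum to $d$.  Thus loops and multiple edges are allowed, and every vertex
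has a multiset of $d$ neighbours.  A {\em random edge} is a pair $(v,u)$
chosen with probability $A_{vu}/(d\,|V|)$.

A {\em colouring} is any map $c$ from $V$ to a set; it need not be proper.
If $(v,u)$ is a random edge, we let $\mu_c$ be the law of $c(v)$ and $\pi_c$
the law of $(c(v),c(u))$.  Both marginals of $\pi_c$ equal $\mu_c$.  For
$k \geq 1$ put
$$\CQ_k(X) = \bigl\{\pi_c \;:\; c \colon V \rightarrow \{1,\dots,k\}\bigr\}.$$
This is a subset of the simplex of probability measures on
$\{1,\dots,k\}^2$, to which we give the $\ell^1$ metric.

Local-global convergence is defined in~\cite{HLS} as Hausdorff convergence of
the analogous sets, with edges replaced by balls of any fixed radius.  All we
need is the following consequence of the definition.  If two sequences $X_i$
and $Y_i$ have the same local-global limit, then for each $k$ the Hausdorff
distance between $\CQ_k(X_i)$ and $\CQ_k(Y_i)$ tends to zero.

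The next statement is the edge-vertex inequality.  Its short proof is
recalled in the appendix.

\begin{proposition} \label{prop:ev}
Fix $k \geq 1$ and $\eta > 0$.  With high probability, every colouring $c$ of
$\GG_N$ with at most $k$ colours satisfies
$$\frac{d}{2} H(\pi_c) - (d-1) H(\mu_c) \geq -\eta.$$
In particular, taking $\eta = 1/2$, with high probability every such
colouring satisfies
\begin{equation} \label{eq:ev}
H(\pi_c) \geq \frac{4}{3} H(\mu_c) - \frac{1}{2}.
\end{equation}
\end{proposition}

It contains the following bound of Bollob\'as~\cite{Bol}.

\begin{corollary} \label{cor:indep}
Suppose $d \geq 4$.  With high probability, every independent set of $\GG_N$
has fewer than $(2 \log d / d) N$ vertices.
\end{corollary}
\begin{proof}
Let $c$ be the indicator function of an independent set of density $\alpha$.
Then $\pi_c$ has masses $0, \alpha, \alpha, 1-2\alpha$, and
$\frac d2 H(\pi_c) - (d-1)H(\mu_c)$ equals
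$$h(\alpha) + d\Bigl((1-\alpha)\log(1-\alpha)
- \tfrac12 (1-2\alpha)\log(1-2\alpha)\Bigr).$$
Expanding in powers of $\alpha$ shows that the term in large brackets is at
most $-\alpha^2/2$.  The whole expression is therefore at most
$\alpha(\log(e/\alpha) - d\alpha/2)$.  For $\alpha \geq 2\log d/d$ this is at
most $(2 \log d/d) \log(e/(2\log d))$, which is a negative constant.
\end{proof}

We will also use a standard fact about hyperplane arrangements.

\begin{lemma} \label{lemma:arrangement}
Let $f_1, \dots, f_a$ be affine functions on $\RR^D$.  As $y$ runs over
$\RR^D$, the set $\{i : f_i(y) \geq 0\}$ takes at most $(a+1)^D$ values.
\end{lemma}
\begin{proof}
Choose one point for each value.  If $\rho > 0$ is small enough, then at each
chosen point $f_i + \rho$ is positive when $f_i \geq 0$ and negative
otherwise.  So the chosen points lie in distinct open regions of an
arrangement of at most $a$ hyperplanes.  The number of such regions is at
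most $\sum_{i \leq D} \binom{a}{i} \leq (a+1)^D$.
\end{proof}

\section{Colour refinement} \label{sec:refine}

Let $c$ be a colouring of a $d$-regular graph.  Its {\em refinements} $c_j$
are defined by $c_0 = c$ and
$$c_{j+1}(v) = \bigl(c_j(v),\ \text{the multiset of the $c_j(u)$ for $u$ a
neighbour of $v$}\bigr).$$
Let $N_j(c)$ be the number of values taken by $c_j$.  For a typical colouring
of a very large graph of large girth, $\log N_j(c)$ grows exponentially in
$j$.  We are interested in colourings for which the growth is much slower.

\begin{definition} \label{def:compressible}
A family $\CF$ of $d$-regular graphs is {\em compressible} if for every
$\delta > 0$ there are positive constants $C$ and $n_0$ with the following
property.  Every $X \in \CF$ with at least $n_0$ vertices has a colouring $c$
such that:
\begin{enumerate}
\item each colour is taken by at most a proportion $\delta$ of the vertices,
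and
\item $\log N_j(c) \leq C(j+1)^C$ for all $j \geq 0$.
\end{enumerate}
\end{definition}

Two lemmas connect this notion with inequality~\eqref{eq:ev}.

\begin{lemma} \label{lemma:edge}
Let $a$ and $a'$ be colourings of a $d$-regular graph, where $a$ has at most
$k$ colours, and let $0 \leq \epsilon \leq 1/2$.  Suppose that $a'(v)$
determines $a(v)$.  Suppose also that to each colour $x$ of $a'$ is attached
a set $D(x)$ of at most $d$ colours of $a$, and that a random edge $(v,u)$
satisfies $a(u) \in D(a'(v))$ with probability at least $1-\epsilon$.  Then
$$H(\pi_a) \leq H(\mu_{a'}) + \log d + h(\epsilon) + \epsilon \log k.$$
In particular $H(\pi_{c_j}) \leq H(\mu_{c_{j+1}}) + \log d$ for every
colouring $c$ and every $j$.
\end{lemma}
\begin{proof}
Let $I$ be the indicator of the event $a(u) \in D(a'(v))$.  By the chain
rule,
$$H(a(v),a(u)) \leq H(a'(v)) + H(I) + H(a(u) \mid a'(v), I).$$
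The second term is at most $h(\epsilon)$, and the third is at most
$\log d + \epsilon \log k$.  For the last assertion take $a = c_j$,
$a' = c_{j+1}$ and $\epsilon = 0$.
\end{proof}

From now on put $\kappa = 3(\log d + 1)$.

\begin{lemma} \label{lemma:growth}
Let $L \geq 1$, and let $h_0, \dots, h_L$ be real numbers such that
\begin{equation} \label{eq:rec}
h_{j+1} \geq \frac43 h_j - \log d - 1 \qquad (0 \leq j < L).
\end{equation}
If $h_L - h_0 < (4/3)^L - 1$, then $h_0 < \kappa + 1$.
\end{lemma}
\begin{proof}
Inequality~\eqref{eq:rec} says that
$h_{j+1} - \kappa \geq \frac43(h_j - \kappa)$.  Iterating it gives
$h_L - h_0 \geq ((4/3)^L - 1)(h_0 - \kappa)$.
\end{proof}

\section{Cayley graphs of linear groups} \label{sec:cayley}

Let $R$ be a finite commutative ring, $G$ a subgroup of $\GL_n(R)$, and
$s_1, \dots, s_d$ a multiset of elements of $G$ that is stable under
inversion.  The associated Cayley graph has vertex set $G$, and the
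neighbours of $g$ are $gs_1, \dots, gs_d$.  Let $\CF_{d,n}$ be the family of
all these graphs, as $R$, $G$ and the $s_i$ vary.

We colour a matrix by evaluating additive characters on it.  For
$x \in \RR/\ZZ$, with representative in $[0,1)$, write
$[x] = \lfloor 4x \rfloor \in \{0,1,2,3\}$.  Given homomorphisms
$\varphi_1, \dots, \varphi_m$ from the additive group $M_n(R)$ to $\RR/\ZZ$,
define
\begin{equation} \label{eq:cayleycolour}
c(g) = ([\varphi_1(g)], \dots, [\varphi_m(g)]).
\end{equation}

\begin{lemma} \label{lemma:cayleyfine}
For each $m$, the $\varphi_i$ can be chosen so that
$$\sum_x \mu_c(x)^2 \leq |G|^{-1} + (3/4)^m.$$
\end{lemma}
\begin{proof}
Choose the $\varphi_i$ independently and uniformly.  Let $g \neq g'$ be
elements of $G$, and let $e \geq 2$ be the additive order of $g - g'$.  Then
$\varphi_i(g - g')$ is uniformly distributed on $\frac1e\ZZ/\ZZ$.  If
$[\varphi_i(g)] = [\varphi_i(g')]$, this element is at distance less than
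$1/4$ from zero.  That happens with probability
$$\frac{2\lceil e/4 \rceil - 1}{e} \leq \frac{e+1}{2e} \leq \frac34.$$
So $c(g) = c(g')$ with probability at most $(3/4)^m$.  Now
$\sum_x \mu_c(x)^2$ is the proportion of pairs in $G \times G$ whose two
members have the same colour.  Its expectation thus satisfies the stated
bound, and hence so does one of its values.
\end{proof}

The next lemma is where the commutativity of $R$ enters.  There are
exponentially many words of a given length in the $s_i$, but their entries
involve only polynomially many monomials.

\begin{lemma} \label{lemma:cayleycount}
For any $\varphi_1, \dots, \varphi_m$ and any $j \geq 0$, the
colouring~\eqref{eq:cayleycolour} satisfies
$$\log N_j(c) \leq m\, n^2 (j+1)^{dn^2} \log\bigl(4 n^{j+1}(d+1)^j\bigr).$$
\end{lemma}
\begin{proof}
Let $W$ be the set of words of length at most $j$ in $s_1, \dots, s_d$, so
that $|W| \leq (d+1)^j$.  By induction on $j$, the colour $c_j(g)$ is
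determined by the tuple $(c(gw))_{w \in W}$.  It is therefore enough to treat
one character $\varphi$ at a time, and to count the tuples
$([\varphi(gw)])_{w \in W}$ as $g$ varies.

Let $b_1, \dots, b_D$ list the matrices $x E$, where $E$ is one of the $n^2$
matrix units and $x$ is a monomial of degree at most $j$ in the $dn^2$
entries of $s_1, \dots, s_d$.  We have $D \leq n^2(j+1)^{dn^2}$.  Multiplying
out, each $w \in W$ is a sum of at most $n^{j+1}$ of the $b_\nu$, with
repetitions allowed.  Write $w = \sum_\nu w_\nu b_\nu$ accordingly, with
non-negative integers $w_\nu$ of sum at most $n^{j+1}$.

For $g \in G$ let $y(g) \in [0,1)^D$ be the point whose $\nu$th coordinate
represents $\varphi(g b_\nu)$.  Let $\lambda_w$ be the linear form
$y \mapsto \sum_\nu w_\nu y_\nu$ on $\RR^D$.  Then
$$\varphi(gw) \equiv \lambda_w(y(g)) \pmod 1
\qquad \text{and} \qquad 0 \leq \lambda_w(y(g)) < n^{j+1}.$$
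Hence the tuple $([\varphi(gw)])_{w \in W}$ is known once we know which of
the inequalities
$$\lambda_w(y) \geq i/4 \qquad (w \in W,\ 1 \leq i < 4n^{j+1})$$
hold at $y = y(g)$.  These inequalities do not depend on $g$, and there are
fewer than $4n^{j+1}(d+1)^j$ of them.  By Lemma~\ref{lemma:arrangement} the
number of tuples is at most $(4n^{j+1}(d+1)^j)^D$.
\end{proof}

\begin{proposition} \label{prop:cayley}
For every $n$, the family $\CF_{d,n}$ is compressible.
\end{proposition}
\begin{proof}
Given $\delta$, choose $m$ and $n_0$ with
$n_0^{-1} + (3/4)^m \leq \delta^2$.  For $|G| \geq n_0$, the colouring of
Lemma~\ref{lemma:cayleyfine} satisfies the first condition of
Definition~\ref{def:compressible}.  By Lemma~\ref{lemma:cayleycount} it
satisfies the second, with $C$ depending only on $m$, $n$ and $d$.
\end{proof}

\begin{example} \label{ex:lps}
The graphs $X^{p,q}$ of~\cite{LPS} have degree $p+1$, and those of~\cite{Mo}
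have degree one more than a prime power.  All are Cayley graphs of $\PGL_2$
or $\PSL_2$ over a finite field.  These groups act faithfully on $2 \times 2$
matrices by conjugation, so the graphs belong to $\CF_{d,4}$.
\end{example}

\section{Supersingular isogeny graphs} \label{sec:isogeny}

Fix a prime $\ell$, and let $d = \ell+1$.  For a prime
$p \equiv 1 \pmod{12}$ different from $\ell$, Pizer's graph has as vertices
the $(p-1)/12$ isomorphism classes of supersingular elliptic curves over
$\overline{\FF}_p$.  The neighbours of $E$ are its quotients by its $\ell+1$
subgroups of order $\ell$.  All these curves have automorphism group
$\{\pm 1\}$, so the adjacency matrix is symmetric.  The graph is
Ramanujan~\cite{Pi}.  Let $\CF_\ell$ be the family of these graphs as $p$
varies.

These graphs are not given as Cayley graphs, and we use endomorphism rings in
place of matrix entries.  By Deuring's theory (see~\cite{Gr}, sections 1 and
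2, or~\cite{Vo}, chapter 42), $\OO = \End(E)$ is a maximal order in the
quaternion algebra $B$ over $\QQ$ ramified at $p$ and $\infty$.  The function
$$Q(x) = 4\Nrd(x) - \Trd(x)^2$$
is a positive definite quadratic form on $B/\QQ$.  The image $\Lambda_E$ of
$\OO$ in $B/\QQ$ is a lattice of rank three, the {\em Gross lattice}, and its
Gram determinant is $4p^2$.

Let $\Delta(E)$ be the least nonzero value of $Q$ on $\Lambda_E$, and put
$P = 2p^{2/3}$.  Hermite's constant in dimension three is $2^{1/3}$, so
$\Delta(E) \leq P$, as was observed by Elkies~\cite{El}.  For an integer
$M \geq 1$ define
\begin{equation} \label{eq:isocolour}
c(E) = \lceil M \Delta(E)/P \rceil \in \{1, \dots, M\}.
\end{equation}

\begin{lemma} \label{lemma:isofine}
There is an absolute constant $C_0$ such that, for fixed $M$ and $p$ large
enough, each colour of~\eqref{eq:isocolour} is taken by at most a proportion
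$C_0/M$ of the vertices.
\end{lemma}
\begin{proof}
Write $\mathrm{cl}(\Delta)$ for the class number of the quadratic order of
discriminant $-\Delta$, or zero if there is no such order.  Let $x \in \OO$
represent a shortest vector of $\Lambda_E$.  This vector is primitive, so
$\ZZ[x] = \QQ(x) \cap \OO$.  Thus the order of discriminant $-\Delta(E)$ is
optimally embedded in $\OO$.  Moreover $\Delta(E) \leq P < p$.

For $\Delta < p$, Eichler's formula (\cite{Gr}, section 1) says that the
number of optimal embeddings of the order of discriminant $-\Delta$ in the
rings $\End(E)$, summed over $E$, is
$\bigl(1 - (\frac{-\Delta}{p})\bigr) \mathrm{cl}(\Delta)$.  So at most
$2\,\mathrm{cl}(\Delta)$ vertices have $\Delta(E) = \Delta$.

By the classical mean value theorem for class numbers (see~\cite{Si}), there
is a constant $\gamma$ with
$\sum_{\Delta \leq t} \mathrm{cl}(\Delta) \sim \gamma t^{3/2}$ as
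$t \rightarrow \infty$.  The number of vertices of colour $i$ is therefore at
most
$$2\gamma P^{3/2}\Bigl(\bigl(\tfrac iM\bigr)^{3/2}
- \bigl(\tfrac{i-1}M\bigr)^{3/2}\Bigr) + o(p)
\;\leq\; \frac{3 \gamma\, 2^{3/2}\, p}{M} + o(p).$$
Since there are $(p-1)/12$ vertices in all, the lemma follows.
\end{proof}

\begin{lemma} \label{lemma:isocount}
For all $p$, $M$ and $j$, the colouring~\eqref{eq:isocolour} satisfies
$$N_j(c) \leq (64M)^6 \ell^{54j}.$$
\end{lemma}
\begin{proof}
Let $\CT$ be the tree of homothety classes of lattices in $\QQ_\ell^2$, and
let $\CT_j$ be the ball of radius $j$ about the class of $\ZZ_\ell^2$.  For
each $E$ choose a basis of the $\ell$-adic Tate module.  This identifies
$\OO \otimes \ZZ_\ell$ with $M_2(\ZZ_\ell)$, and attaches to each vertex $z$
of $\CT$ a quotient $E_z$ of $E$ by a cyclic subgroup of $\ell$-power order.
The neighbours of $z$ give the neighbours of $E_z$, with multiplicity.
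Consequently $c_j(E)$ is determined by the tuple $(c(E_z))_{z \in \CT_j}$,
and we bound the number of such tuples.

The isogeny $E \rightarrow E_z$ identifies $\End(E_z)$ with the order of $B$
that agrees with $\OO$ away from $\ell$, and is the stabilizer of the lattice
$z$ at $\ell$.  Let $\Lambda_z$ be its image in $B/\QQ$.  Then $\Delta(E_z)$
is the least nonzero value of $Q$ on $\Lambda_z$, and for $z \in \CT_j$ we
have
\begin{equation} \label{eq:sandwich}
\ell^j \Lambda_E \subset \Lambda_z \subset \ell^{-j}\Lambda_E.
\end{equation}

By Hermite's reduction theory, $\Lambda_E$ has a basis $e_1,e_2,e_3$ such
that $Q(e_1)Q(e_2)Q(e_3)$ is at most $(4/3)^3$ times the Gram determinant.
The squared distance from $e_i$ to the plane spanned by the other two is then
at least $(3/4)^3 Q(e_i)$.  Hence for all real $x_1,x_2,x_3$ and each $i$,
\begin{equation} \label{eq:reduced}
Q(x_1e_1 + x_2e_2 + x_3e_3) \geq \tfrac{27}{64}\, x_i^2\, \Delta(E).
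\end{equation}
Use this basis to identify $B/\QQ$ with $\QQ^3$.  We record two pieces of
data about $E$.

The first is the triple of images of the $e_i$ in $M_2(\ZZ_\ell)/\ZZ_\ell$,
taken modulo $\ell^{2j}$.  There are at most $\ell^{18j}$ possibilities for
it.  By~\eqref{eq:sandwich}, it determines the subset $\Lambda_z$ of $\QQ^3$
for every $z \in \CT_j$.

To describe the second, let $\Omega$ be the set of nonzero vectors in
$\ell^{-j}\ZZ^3$ all of whose coordinates have absolute value less than
$2\ell^j$.  Then $|\Omega| < 64\,\ell^{6j}$.  We record which of the
inequalities
$$Q(x)/P \leq i/M \qquad (x \in \Omega,\ 1 \leq i \leq M)$$
hold.  These are fixed affine inequalities in the six coefficients of the
form $Q/P$ on $\QQ^3$.  By Lemma~\ref{lemma:arrangement} there are at most
$(64M\ell^{6j})^6$ possibilities.

Now let $z \in \CT_j$, and let $x$ be a shortest nonzero vector of
$\Lambda_z$.  By~\eqref{eq:sandwich} we have $x \in \ell^{-j}\ZZ^3$ and
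$Q(x) \leq \ell^{2j}\Delta(E)$.  So $x \in \Omega$ by~\eqref{eq:reduced}.  It
follows that $c(E_z)$ is the least $i$ such that some
$x \in \Omega \cap \Lambda_z$ satisfies $Q(x)/P \leq i/M$.  The two pieces of
data therefore determine the whole tuple $(c(E_z))_{z \in \CT_j}$.
\end{proof}

Taking $M \geq C_0/\delta$ in these two lemmas, we obtain:

\begin{proposition} \label{prop:isogeny}
For every prime $\ell$, the family $\CF_\ell$ is compressible.
\end{proposition}

\begin{remark}
The colouring~\eqref{eq:isocolour} is defined in terms of $\End(E)$.  We make
no claim that it can be computed efficiently from the $j$-invariant, and
nothing here gives an attack on cryptographic uses of these graphs.
\end{remark}

\section{Comparison with random graphs} \label{sec:compare}

We can now prove the main results.  The first holds in every degree, and needs
no assumption on eigenvalues or girth.

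\begin{theorem} \label{thm:lg}
Let $\CF$ be a compressible family of $d$-regular graphs.  There exist $k$,
$n_0$ and $\epsilon > 0$ such that the following holds with high probability.
For every $X \in \CF$ with at least $n_0$ vertices, $\CQ_k(X)$ contains a
point at distance at least $\epsilon$ from $\CQ_k(\GG_N)$.
\end{theorem}
\begin{proof}
Apply Definition~\ref{def:compressible} with $\delta = e^{-\kappa-1}$,
obtaining $C$ and $n_0$.  Choose $L \geq 1$, and then $k$, so that
\begin{equation} \label{eq:L}
C(L+1)^C < (4/3)^L - 1, \qquad k = \lfloor \exp(C(L+1)^C) \rfloor.
\end{equation}
Let $X \in \CF$ have at least $n_0$ vertices, let $c$ be the colouring given
by the definition, and put $h_j = H(\mu_{c_j})$.  Each of $c_0, \dots, c_L$
has at most $k$ colours, so $h_L - h_0 \leq \log k < (4/3)^L - 1$.  On the
other hand $h_0 \geq \log(1/\delta) = \kappa+1$.  By
Lemma~\ref{lemma:growth}, inequality~\eqref{eq:rec} fails for some $j < L$.
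For this $j$, Lemma~\ref{lemma:edge} gives
$$H(\pi_{c_j}) \leq h_{j+1} + \log d < \frac43 H(\mu_{c_j}) - 1.$$

Consider probability measures $\pi$ on $\{1,\dots,k\}^2$, and write $\mu$ for
the first marginal of $\pi$.  The conditions
$$H(\pi) \leq \frac43 H(\mu) - 1 \qquad \text{and} \qquad
H(\pi) \geq \frac43 H(\mu) - \frac12$$
define two disjoint compact sets.  Choose $\epsilon > 0$ no larger than the
distance between them.  We have just seen that $\CQ_k(X)$ meets the first
set.  By Proposition~\ref{prop:ev}, with high probability $\CQ_k(\GG_N)$ lies
in the second.
\end{proof}

\begin{corollary} \label{cor:lg}
Almost surely, no subsequence of $(\GG_N)$ has the same local-global limit as
a sequence of $d$-regular graphs, of sizes tending to infinity, taken from
one of the following families:
\begin{enumerate}
\item the graphs of Lubotzky-Phillips-Sarnak;
\item the graphs of Morgenstern;
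\item the supersingular isogeny graphs $\CF_\ell$;
\item the Cayley graphs $\CF_{d,n}$, for any fixed $n$.
\end{enumerate}
\end{corollary}
\begin{proof}
These families are compressible, by Propositions~\ref{prop:cayley}
and~\ref{prop:isogeny} and Example~\ref{ex:lps}.  By the Borel-Cantelli
lemma, the conclusion of Theorem~\ref{thm:lg} almost surely holds for all
large $N$.
\end{proof}

The colouring problem in Theorem~\ref{thm:lg} prescribes the frequencies of
the colours.  When the eigenvalues are small, such global constraints can be
avoided.  Recall that a {\em homomorphism} from $X$ to a simple graph $T$ is
a map on vertices that sends edges to edges.  If $X$ has loops, as an isogeny
graph may, we disregard them in this definition.

\begin{theorem} \label{thm:hom}
Let $\CF$ be a compressible family of $d$-regular graphs.  Suppose that the
second largest adjacency eigenvalue (counted with multiplicity) of each
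member is at most $\lambda$, where $\lambda \geq 0$ and
$$\lambda + 2 < \frac{d}{2\log d}.$$
Then there exist a finite simple graph $T$ and positive constants $n_0$ and
$\epsilon$ such that:
\begin{enumerate}
\item every $X \in \CF$ with at least $n_0$ vertices has a homomorphism to
$T$, and
\item with high probability, every map from the vertices of $\GG_N$ to those
of $T$ sends more than a proportion $\epsilon$ of the edges to non-edges.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $r = \lfloor \lambda \rfloor + 2$.  The hypothesis forces $d \geq 4$, and
lets us choose $\theta > 0$ with
\begin{equation} \label{eq:theta}
\frac{1-\theta}{r} - \theta > \frac{2\log d}{d}.
\end{equation}
Let $K = \exp((\kappa+1)/\theta)$.  Apply Definition~\ref{def:compressible}
with $\delta = 1/(dK)$, obtaining $C$ and $n_0$, and choose $L$ and $k$ as
in~\eqref{eq:L}.

\smallskip
\noindent{\em Colouring small sets.}
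Let $X \in \CF$ have vertex set $V$ of size at least $n_0$, and let $c$ be
the colouring given by the definition.  If $W \subset V$ has at most $|V|/d$
elements, then splitting off the constant part of its indicator function
gives
$$\sum_{v,u \in W} A_{vu} \leq \frac{d\,|W|^2}{|V|} + \lambda |W|
\leq (\lambda+1)|W|.$$
So every such nonempty $W$ has a vertex with at most $r-1$ neighbours in $W$.
By induction, the graph induced on $W$, without its loops, has a proper
colouring with $r$ colours.  This applies to $W = c^{-1}(S)$ whenever $S$ is
a set of at most $K$ values of $c$.  For each such $S$, fix a proper
colouring $f_S \colon c^{-1}(S) \rightarrow \{1,\dots,r\}$.

\smallskip
\noindent{\em Construction of $T$.}
Attach to $v \in V$ the label
$$\Psi(v) = \bigl(c_L(v),\ (f_S(v))_{S \ni c(v)}\bigr).$$
Let $T_X$ be the graph whose vertices are the labels that occur, and whose
edges are the images under $\Psi$ of the edges of $X$ other than loops.  If
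two distinct adjacent vertices have the same value $x$ of $c$, they are
separated by $f_{\{x\}}$.  Thus $T_X$ has no loops.  It has at most
$k\,r^{2^k}$ vertices, so only finitely many isomorphism classes of graphs
$T_X$ arise.  Choose representatives $T_{X_1}, \dots, T_{X_s}$, and let $T$
be their disjoint union.  The first assertion is now clear.

For $0 \leq j \leq L$, the label $\Psi(v)$ determines $c_j(v)$.  We may
therefore define a colouring $a_j$ of $T$ by sending the vertex $\Psi(v)$ of
$T_{X_i}$ to $(i, c_j(v))$.  These colourings have three properties.
\begin{itemize}
\item[(a)] For $j < L$, the value $a_{j+1}(t)$ determines $a_j(t)$, together
with a set of at most $d$ colours that contains $a_j(t')$ for every neighbour
$t'$ of $t$.  This holds because each edge of $T$ comes from an edge of some
$X_i$.
\item[(b)] On each colour class of $a_0$, the colouring $a_L$ takes at most
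$k$ values.
\item[(c)] If $S$ is a set of at most $K$ values of $a_0$, then the subgraph
of $T$ induced on $a_0^{-1}(S)$ has a proper colouring with $r$ colours.  On
$T_{X_i}$ it is given by the coordinate $f_{S_i}$ of the label, where
$S_i = \{x : (i,x) \in S\}$.
\end{itemize}

\smallskip
\noindent{\em Maps from a random graph.}
Let $|T|$ be the number of vertices of $T$.  Choose $0 < \epsilon \leq 1/2$
so small that $h(\epsilon) + \epsilon\log|T| \leq 1/2$ and
$\epsilon d/2 \leq \theta$.  With high probability, $\GG_N$ satisfies
both~\eqref{eq:ev}, for all colourings with at most $|T|$ colours, and the
conclusion of Corollary~\ref{cor:indep}.  Assume that it does, and suppose
that a map $\psi$ from its vertices to those of $T$ sends at most a
proportion $\epsilon$ of the edges to non-edges.  Call these edges bad.

Put $b_j = a_j \circ \psi$ and $h_j = H(\mu_{b_j})$.  By~\eqref{eq:ev},
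property (a) and Lemma~\ref{lemma:edge},
$$\frac43 h_j - \frac12 \leq H(\pi_{b_j}) \leq h_{j+1} + \log d + \frac12
\qquad (0 \leq j < L).$$
So~\eqref{eq:rec} holds.  By (b) and~\eqref{eq:L} we have
$h_L - h_0 \leq \log k < (4/3)^L - 1$.  Lemma~\ref{lemma:growth} now gives
$h_0 < \kappa+1$.

Let $S$ be the set of colours $x$ with $\mu_{b_0}(x) > 1/K$, so that
$|S| \leq K$.  The non-negative function $-\log \mu_{b_0}(b_0(v))$ of the
vertex $v$ has mean $h_0$.  It is at least $(\kappa+1)/\theta$ when
$b_0(v) \notin S$.  By Markov's inequality, at least $(1-\theta)N$ vertices
have $b_0(v) \in S$.

Colour these vertices by pulling back the colouring of (c) along $\psi$.
Some colour class has at least $(1-\theta)N/r$ vertices, and every edge
inside it is bad.  There are at most $\epsilon dN/2 \leq \theta N$ bad edges.
Deleting an endpoint of each leaves an independent set of at least
$((1-\theta)/r - \theta)N$ vertices.  By~\eqref{eq:theta} this contradicts
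Corollary~\ref{cor:indep}.
\end{proof}

\begin{corollary} \label{cor:hom}
If $d \geq 1000$, the conclusion of Theorem~\ref{thm:hom} holds for the
$d$-regular graphs of Lubotzky-Phillips-Sarnak, of Morgenstern, and of Pizer.
\end{corollary}
\begin{proof}
These families are compressible, and consist of connected Ramanujan graphs.
So we may take $\lambda = 2\sqrt{d-1}$, and
$2\sqrt{d-1} + 2 < d/(2\log d)$ for all $d \geq 1000$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:hom} also separates the two kinds of graph in the sense of
right convergence~\cite{BCKL}, that is, by a free energy.  Consider the spin
system whose spins are the vertices of $T$, in which an edge has weight $1$
if it is sent to an edge and weight $e^{-\beta}$ otherwise; loops are again
disregarded.  Its partition function is at least $1$ on every large member of
$\CF$.  On $\GG_N$ it is, with high probability, at most
$|T|^N e^{-\beta\epsilon dN/2}$, which is less than $e^{-N}$ when $\beta$ is
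a large enough constant.
\end{remark}

\begin{remark}
The number of colours in Theorem~\ref{thm:lg}, and the graph $T$ of
Theorem~\ref{thm:hom}, are very large.  We do not know whether $T$ can be
taken to be a complete graph, or whether Corollary~\ref{cor:hom} holds in
every degree.  The method also says nothing about Cayley graphs of groups of
unbounded rank, such as the symmetric groups.
\end{remark}

\section{Appendix: The first moment} \label{sec:appendix}

We prove Proposition~\ref{prop:ev}.  In the configuration model, each of the
$N$ vertices carries $d$ half-edges.  The $dN$ half-edges are put in a
uniformly random order, and the first is joined to the second, the third to
the fourth, and so on.  The resulting graph is simple with probability
bounded away from zero, and conditioned on being simple it is distributed as
$\GG_N$ (\cite{Bol2}, chapter 2).  It therefore suffices to work in this
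model.

We use the standard estimate for types.  Over an alphabet of size $k$,
sequences of length $m$ have at most $(m+1)^k$ different empirical
distributions.  If $\nu$ is one of them, the number of sequences with
empirical distribution $\nu$ lies between $(m+1)^{-k}e^{mH(\nu)}$ and
$e^{mH(\nu)}$.

There are at most $(dN+1)^{k^2}$ possible values $\pi$ of $\pi_c$.  Fix one,
with marginal $\mu$.  At most $e^{NH(\mu)}$ colourings $c$ of the vertices
have $\mu_c = \mu$.  Fix such a $c$, and give each half-edge the colour of
its vertex.  The random order then produces a uniformly random sequence of
$dN$ colours with empirical distribution $\mu$.  There are at least
$(dN+1)^{-k}e^{dNH(\mu)}$ such sequences.

Read the sequence as a list of $dN/2$ ordered pairs, with empirical
distribution $\nu$.  Then $\pi_c = \pi$ if and only if $\pi$ is the average
of $\nu$ and its transpose.  In that case $H(\nu) \leq H(\pi)$, by concavity.
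So at most $(dN+1)^{k^2} e^{(dN/2)H(\pi)}$ of the sequences give
$\pi_c = \pi$.

The expected number of colourings $c$ with $\pi_c = \pi$ is therefore at most
$$(dN+1)^{k^2+k} \exp\Bigl(N\Bigl(\frac d2 H(\pi) - (d-1)H(\mu)\Bigr)\Bigr).$$
Summing over the $\pi$ that violate the inequality of
Proposition~\ref{prop:ev}, we find that a violating colouring exists with
probability at most $(dN+1)^{2k^2+k}e^{-\eta N}$.  Finally,
\eqref{eq:ev} follows from the case $\eta = 1/2$, because
$2(d-1)/d \geq 4/3$ and $1/d \leq 1/2$.

\end{document}
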